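# Finite-time blow-up from arbitrarily small data for the incompressible Navier–Stokes–Korteweg system and for viscous non-resistive MHD

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burtea and Charve proved local well-posedness in critical Besov spaces for the inhomogeneous incompressible Navier–Stokes–Korteweg system. For small data they obtained a lifespan of order at least $1/\bar\kappa$, where $\bar\kappa$ is the capillarity, and left global existence open. We show that global existence fails, in every dimension $n\ge2$ and for all viscosity and capillarity laws. A fluid initially at rest, with density arbitrarily close to a constant in $C^{1,\delta}$ and in a subcritical Besov space, can develop an infinite density gradient at a time of order $1/\bar\kappa$. The same method gives blow-up from arbitrarily small Hölder data for the viscous non-resistive MHD equations on $\mathbb R^2$ and $\mathbb R^3$.

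## 1. Introduction

### 1.1 The problem and known results

On $\mathbb R^n$, $n\ge2$, consider

$$
\begin{cases}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \operatorname{div}u=0,\\
\rho(\partial_tu+u\cdot\nabla u)-\bar\mu\operatorname{div}(\mu(\rho)D(u))+\nabla P=-\bar\kappa\operatorname{div}(k(\rho)\nabla\rho\otimes\nabla\rho).
\end{cases}\tag{NSIK}
$$

Here $D(u)=\nabla u+\nabla u^T$, the constants $\bar\mu,\bar\kappa$ are positive, and $\mu,k$ are smooth with $\mu(1)=k(1)=1$. Let $\mathcal E_p(T)$ be the class of solutions on $[0,T]$ with

$$
\rho-1,\ \nabla\rho\in C_t\dot B^{n/p}_{p,1},\qquad \partial_t\rho\in L^\infty_t\dot B^{n/p-1}_{p,1}\cap L^2_t\dot B^{n/p}_{p,1},
$$

$$
u\in C_t\dot B^{n/p-1}_{p,1},\qquad \partial_tu,\ \nabla^2u,\ \nabla P\in L^1_t\dot B^{n/p-1}_{p,1}.
$$

These classes increase with $p$.

**Theorem A** (Burtea–Charve [3, Theorem 2]). *Let $1\le p<2n$. Suppose that $u_0\in\dot B^{n/p-1}_{p,1}$ is divergence free, that $\nabla\rho_0\in\dot B^{n/p}_{p,1}$, and that $\rho_0-1$ is small in $\dot B^{n/p}_{p,1}$. Then (NSIK) has a unique local solution in $\mathcal E_p$. If $u_0/\bar\mu$ is also small, its lifespan is at least $c\bar\mu/\bar\kappa$, with $c$ depending on the norms of $\rho_0$.*

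For $\bar\kappa=0$ and constant viscosity, small solutions are global [9]. The question left by [3] is whether this remains true with capillarity. Other local results are in [16, 18, 20], and a continuation criterion is in [13]. I know of no previous example of a singularity for (NSIK).

The preprint [17] asserts global existence for small data, together with $\sup_t t^{1/2}\|\nabla\rho(t)\|_\infty<\infty$. This conflicts with Theorem 1 below, but it also fails for an independent reason. Transport conserves $\|\rho-1\|_1$ and $\|\rho-1\|_\infty$, and $\|\rho-1\|_\infty^{n+1}\le C\|\rho-1\|_1\|\nabla\rho\|_\infty^n$. So $\|\nabla\rho\|_\infty$ cannot decay.

A closely related system is

$$
\begin{cases}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla P=b\cdot\nabla b,\\
\partial_tb+u\cdot\nabla b=b\cdot\nabla u,\qquad \operatorname{div}u=\operatorname{div}b=0.
\end{cases}\tag{MHD}
$$

Its local theory is due to [11, 5, 14]. In particular, by [14], data in $\dot B^{n/p-1}_{p,1}\times\dot B^{n/p}_{p,1}$ with $1\le p\le2n$ give a unique local solution with

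$$
u\in C_t\dot B^{n/p-1}_{p,1}\cap L^1_t\dot B^{n/p+1}_{p,1},\qquad b\in C_t\dot B^{n/p}_{p,1}.\tag{1}
$$

Global solutions are known near a nonzero constant magnetic field; see for instance [15]. The behaviour of small solutions without a background field has remained open; see the discussion in [7]. The norm inflation results [6, 2, 19] concern spaces in which the problem is ill-posed.

### 1.2 New results

**Theorem 1.** *Let $n\ge2$ and $\frac{4n}{3n-2}<p<2n$. Put $\tilde p=p$ if $p>n$, and $\tilde p=3n/2$ otherwise. There are $\delta,\varepsilon_0,c_0,C_0>0$, depending only on $n,p,\mu,k$, with the following property. Let $\bar\mu,\bar\kappa>0$ and $0<\varepsilon\le\varepsilon_0\min(1,\bar\mu/\sqrt{\bar\kappa})$, and set*

$$T_*=\frac{c_0\,\bar\mu}{\bar\kappa\,\varepsilon^2}.$$

*There is a density $\rho_0$, smooth outside the origin and equal to $1$ for $|x|\ge C_0$, with*

$$\|\rho_0-1\|_{B^{1+n/p+\delta}_{p,1}}\le C_0\varepsilon,$$

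*such that (NSIK) with data $(\rho_0,0)$ has a solution on $[0,T_*)$ with these properties.*

1. *It has finite energy and bounded velocity. For every $T'<T_*$ it is the unique solution in $\mathcal E_{\tilde p}(T')$.*
2. *For $0\le t<T_*$,*
$$\|\nabla\rho(t)\|_\infty\asymp\Big(\frac{\bar\mu}{\bar\kappa\,(T_*-t)}\Big)^{1/2}.$$

*In particular these data have no solution in $\mathcal E_p(T_*)$.*

**Theorem 2.** *Let $n\in\{2,3\}$ and $n<p<2n$. There are $\delta,\varepsilon_0,c_0,C_0>0$ with the following property. For $\nu>0$ and $0<\varepsilon\le\varepsilon_0\nu$, there is a compactly supported divergence-free field $b_0$, smooth outside the origin, with*

$$\|b_0\|_{B^{n/p+\delta}_{p,1}}\le C_0\varepsilon,$$

*such that the solution of (MHD) in the class (1) with data $(u,b)=(0,b_0)$ has lifespan $T_*=c_0\nu/\varepsilon^2$. It has finite energy, and $\|b(t)\|_\infty\asymp(\nu/(T_*-t))^{1/2}$.*

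Thus $\rho_0-1$ is small in $C^{1,\delta}$ and $b_0$ is small in $C^{\delta}$. For $n\ge3$ one may take $p=2$ in Theorem 1, so that $\rho_0-1$ is small in $H^s$ for some $s>n/2+1$. Fixing $\varepsilon$ and letting $\bar\kappa\to0$ shows that the lifespan $\bar\mu/\bar\kappa$ in Theorem A is optimal on bounded sets of data.

The exponent $\delta$ is small. I do not prove blow-up for $C^\infty$ data.

### 1.3 Method

The data are sums of disjoint wave packets, one for each dyadic scale. Each packet is a fine laminate filling a thin column near the $x_n$-axis. A hyperbolic flow flattens the column and amplifies the density gradient. The averaged capillary stress of the flattened packet then reinforces the same flow at all smaller scales.

Each packet supplies only a small fraction of the strain, so it is transported almost passively. This idea comes from Elgindi's work on the Euler equations [10]; see also Kiselev–Šverák [12]. The use of infinitely many separated pieces follows Córdoba, Martínez-Zoroa and Zheng [8].

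The oscillations make $\nabla^2\rho$ too large to be useful. Modulo pressure, however, the force involves only derivatives of $\nabla\rho$ tangent to the level sets, and these satisfy a closed equation. This is in the spirit of Chemin's striated regularity [4].

## 2. Reduction

We write $(\nabla u)_{\alpha\beta}=\partial_\beta u_\alpha$, and $\mathbb P$ is the Leray projector. Consider

$$
\begin{cases}
\partial_t\phi+u\cdot\nabla\phi=0,\qquad\operatorname{div}u=0,\qquad u(0)=0,\\
\eta(1+F_1(\phi))(\partial_tu+u\cdot\nabla u)-\Delta u-\operatorname{div}(F_2(\phi)D(u))+\nabla P=-\operatorname{div}(\nabla\phi\otimes\nabla\phi).
\end{cases}\tag{2}
$$

**Proposition 3.** *Let $n,p$ be as in Theorem 1. There are $T,\delta,\eta_0,C>0$ and $r_0>n$ with the following property. Let $0<\eta\le\eta_0$, and let $F_1,F_2\in C^1(\mathbb R)$ satisfy $F_i(0)=0$ and $|F_i'|\le\eta_0$. Then (2) has a solution on $[0,T)$, with $u$ bounded, such that:*

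*(a) $\phi(0)$ is smooth outside the origin, and $\|\phi(0)\|_{B^{1+n/p+\delta}_{p,1}}\le C$.*

*(b) $\phi(t)$ is supported in $\{|x|\le C\}$, $\|\phi(t)\|_{W^{1,4n}}\le C$, and $C^{-1}\le(T-t)^{1/2}\|\nabla\phi(t)\|_\infty\le C$.*

*(c) $u,\ \partial_tu,\ \nabla^2u,\ \nabla(P+|\nabla\phi|^2)\in L^3(0,T';L^r)$ for all $T'<T$ and $1<r\le r_0$.*

**Proof of Theorem 1 from Proposition 3.** Let $\Theta$ be smooth, with $\Theta'$ compactly supported, and equal near $0$ to the inverse of $\rho\mapsto\int_1^\rho\sqrt{k}$. Apply the proposition with

$$\eta=\bar\kappa\varepsilon^2/\bar\mu^2,\qquad F_1(s)=\Theta(\varepsilon s)-1,\qquad F_2(s)=\mu(\Theta(\varepsilon s))-1.$$

If $\varepsilon_0$ is small, then $(\Theta(\varepsilon\phi),\bar\mu\eta u,\bar\mu^2\eta P)(\bar\mu\eta t,x)$ solves (NSIK) up to $T_*=T/(\bar\mu\eta)$. The bound on $\rho_0$ and the blow-up rate follow from (a) and (b).

By Bernstein's inequality, $L^{r_1}\cap L^{r_2}\subset\dot B^{n/\tilde p-1}_{\tilde p,1}$ if $r_1<n<r_2\le\tilde p$. So (c) gives the required regularity of $u$, and also $\nabla u\in L^1(0,T';B^{n/\tilde p}_{\tilde p,1})$. Transport by such a field preserves the algebra $B^{n/\tilde p}_{\tilde p,1}$, with continuity in time [1, Theorems 3.14 and 3.19]. Since

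$$(\partial_t+u\cdot\nabla)\nabla\phi=-\nabla u^T\nabla\phi,$$

we get $\nabla\phi\in C([0,T'];B^{n/\tilde p}_{\tilde p,1})$. The usual product and composition laws give the conditions on $\rho$, $\partial_t\rho$ and $\nabla P$.

By (b), $\|\rho(t)-1\|_{\dot B^{n/\tilde p}_{\tilde p,1}}\le C\varepsilon$ for all $t<T_*$. Hence the uniqueness in Theorem A applies from every starting time. A solution in $\mathcal E_p(T_*)\subset\mathcal E_{\tilde p}(T_*)$ would therefore equal ours. It would also have bounded $\nabla\rho$, which is impossible. ∎

Sections 3–6 prove Proposition 3.

## 3. The model problem

Write $x=(x',x_n)$ and set

$$q=2n,\qquad d=n-1,\qquad A=\operatorname{diag}(1,\dots,1,-d).$$

Call a vector field *symmetric* if it is divergence free and equivariant under $O(n-1)\times O(1)$. For such a field, $u_\alpha=0$ on $\{x_\alpha=0\}$, and the mean of $\nabla u$ over a centred ball is a multiple of $A$.

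Let $\mathcal T\Sigma=-(-\Delta)^{-1}\mathbb P\operatorname{div}\Sigma$ be the Stokes velocity of a stress $\Sigma$. Its kernel is smooth outside $0$ and homogeneous of degree $1-n$. The Calderón–Zygmund and Hardy–Littlewood–Sobolev inequalities give

$$\|\nabla\mathcal T\Sigma\|_r\le C_r\|\Sigma\|_r\quad(1<r<\infty),\qquad\|\mathcal T\Sigma\|_q\le C\|\Sigma\|_{q/3}.\tag{3}$$

If $\Sigma$ is equivariant, bounded, and compactly supported away from $0$, then

$$\nabla\mathcal T\Sigma(0)=\Big(\int K:\Sigma\,dx\Big)A,\tag{4}$$

where $K$ is smooth outside $0$ and homogeneous of degree $-n$.

Fix a nonzero invariant function $\chi\in C_c^\infty(\{1<|y'|<2,\ 1<|y_n|<2\})$. Define

$$G(\Phi)=\tfrac12e^{2d\Phi}\int K_{nn}(e^{\Phi A}y)\chi(y)^2\,dy.$$

This is the strain (4) generated by the stress $\frac12e^{2d\Phi}\chi^2(e^{-\Phi A}x)\,e_n\otimes e_n$. The maps $e^{\Phi A}$ preserve $|y'|^{n-1}|y_n|$, so $|e^{\Phi A}y|\ge1$ on $\operatorname{supp}\chi$. Hence

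$$|G(\Phi)|+|G'(\Phi)|\le Ce^{2d\Phi}.\tag{5}$$

**Lemma 4.** *The function $e^{-(n-2)\Phi}G(\Phi)$ is bounded and has a positive limit as $\Phi\to+\infty$.*

*Proof.* The operator $f\mapsto\partial_n(\mathcal T(fe_n\otimes e_n))_n$ has symbol $\xi_n^2|\xi'|^2/|\xi|^4$. Apply Fourier inversion at $0$, and substitute $\zeta'=e^\Phi\xi'$ and $s=\xi_n/|\xi'|$. Since $A_{nn}<0$, we obtain, for some $c>0$,

$$G(\Phi)=-c\,e^{(n-2)\Phi}\iint\frac{s^2}{(1+s^2)^2}\,|\zeta'|\,\widehat{\chi^2}\big(\zeta',e^{-n\Phi}|\zeta'|s\big)\,ds\,d\zeta'.$$

The integral is bounded. By dominated convergence it tends to a positive multiple of $(-\Delta')^{1/2}\bar\chi(0)$, where $\bar\chi(y')=\int\chi^2dy_n$. Since $\bar\chi$ vanishes near $0$, this is a negative multiple of $\int\bar\chi(y')|y'|^{-n}dy'>0$. ∎

We normalize $\chi$ so that the limit is $1$. The next lemma provides the self-similar history of a packet.

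**Lemma 5.** *Let $G$ be smooth and $S_1>0$. Assume one of the following.*

*(i) $|G(\Phi)|\le C\min(1,e^{2\Phi})$, and for some $R$ we have $G>0$ on $[R-1,\infty)$ and $\inf_{\Phi\le R-1}\int_\Phi^RG>0$.*

*(ii) For some $a>0$, $e^{-a\Phi}G(\Phi)$ is bounded and tends to $1$ at $+\infty$, and $S_1<2/a$.*

*Then there is $\Psi\in C^1([0,\infty))$ such that*

$$-z\Psi'(z)=\int_0^zG(\Psi(s))\,ds,\qquad-\Psi'(z)\asymp\frac1{1+z},\qquad e^{\Psi(z)}\le C(1+z)^{-S_1}.\tag{6}$$

*Proof.* Given $\Psi(0)=\Psi_0$, Picard iteration solves the equation for as long as $\Psi$ stays bounded. Put $Q=-z\Psi'$, so that $Q'=G(\Psi)$. We may assume $S_1>1$ in case (i) and $S_1>1/a$ in case (ii).

It suffices to show, for large $\Psi_0$, that $Q>0$ for $z>0$ and that $Q\ge S_1$ for large $z$. Indeed, $G(\Psi)$ is then integrable, so $Q$ is bounded. Also $-\Psi'(0)=G(\Psi_0)>0$.

*Case (i).* While $\Psi\ge R$, the function $Q$ is positive and increasing. So $\Psi$ reaches $R$ at some point $Z$. We have $(Q^2)'=-2zG(\Psi)\Psi'$ and $|\Psi'|\le\|G\|_\infty$. Therefore

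$$Q(Z)^2\ge2\,\frac{\Psi_0-R-1}{\|G\|_\infty}\int_R^{R+1}G\ \longrightarrow\ \infty\qquad(\Psi_0\to\infty).$$

For $z\ge Z$, as long as $Q\ge Q(Z)/2$, the inverse function $z(\Phi)$ of $\Psi$ satisfies $1\le z(\Phi)/Z\le e^{2(R-\Phi)/Q(Z)}$. Moreover

$$Q^2=Q(Z)^2+2Z\int_\Psi^R\frac{z(\Phi)}ZG(\Phi)\,d\Phi.$$

The integral is nonnegative when $\Psi\ge R-1$. Because $|G|\le Ce^{2\Phi}$, it differs from $\int_\Psi^RG$ by $o(1)$ as $\Psi_0\to\infty$, uniformly in $\Psi$. So it is always nonnegative for large $\Psi_0$. By continuity, $Q\ge Q(Z)$ on $[Z,\infty)$.

*Case (ii).* Write $\Psi(z)=\Psi_0+\psi(e^{a\Psi_0}z)$. Then $\psi$ solves the same equation with nonlinearity $e^{-a\Psi_0}G(\Psi_0+\psi)$. This is bounded by $Ce^{a\psi}$ and converges locally uniformly to $e^{a\psi}$. By Gronwall's inequality, $\psi$ converges in $C^1([0,Z])$, for each $Z$, to the explicit solution

$$\psi_\infty(z)=-\tfrac2a\log(1+az/2).$$

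As long as $-z\psi'\ge S_1$ beyond $Z$, the total variation of $-z\psi'$ there is at most

$$Ce^{a\psi(Z)}\int_Z^\infty(s/Z)^{-aS_1}ds\le C'/Z.$$

Choose $Z$ with $Z/(1+aZ/2)-C'/Z>S_1$, and then $\Psi_0$ large. By continuity, $-z\psi'>S_1$ on $[Z,\infty)$. ∎

By Lemma 4 and (5), case (i) applies when $n=2$, and case (ii) applies with $a=n-2$ when $n\ge3$. Fix $S<S_1$, with $S_1<2/(n-2)$ if $n\ge3$, such that

$$S(5d-4)\ge8,\qquad S(d-n/p)>\tfrac12.\tag{7}$$

This is possible because $p>4n/(3n-2)$, and because $8/(5n-9)<2/(n-2)$ for $n\ge3$. Fix $\Psi$ as in (6).

Since $dS\ge1$, (5) and (6) give a constant $C_1$ such that

$$|G(\Phi)|+|G'(\Phi)|\le C_1(1+z)^{-2}\quad\text{if }\ \Phi\le\Psi(z)+(S_1-S)\log(1+z).\tag{8}$$

Define

$$w(z)=\frac1{1+z}\exp\Big(4C_1\int_0^z(1+s)^{-3/2}ds\Big)\asymp\frac1{1+z},\qquad W(z)=\int_0^zw.$$

For $s\le z$ we have $W(s)\le(1+s)w(s)\log(1+s)$ and $\log(1+s)\le\frac z{1+z}\sqrt{1+s}$. Integrating gives

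$$\int_0^z\frac{W(s)}{(1+s)^2}\,ds\le\frac{z\,w(z)}{4C_1}.\tag{9}$$

## 4. A compact convex set of velocities

Let $0<h\le1/10$ be small and $0<\eta\le1$. Until the end of Section 6.1, constants are independent of $h$ and $\eta$. For $j\in\mathbb Z$ and $0\le t<T$, set

$$T=h,\qquad\ell_j=2^{-j},\qquad\tau_j=(1+h)^{-j},\qquad z_j=\frac{T-t}{\tau_j},$$

$$m_j=\frac h{\tau_j}=\frac{z_{j+1}-z_j}{T-t},\qquad\omega_j(t)=\frac{m_j}{(1+z_j)^2}.$$

Then

$$\int_0^T\omega_j\,dt\le h,\qquad\omega_i\le(1+h)^{|i-j|}\omega_j,\qquad\sum_{i\le j}\omega_i\le\frac C{\tau_j+T-t}.\tag{10}$$

The last bound follows by comparison with $\int(1+z)^{-2}dz$.

For $j\ge0$, the model strain at scale $\ell_j$ is $\bar\sigma_j=-\tau_j^{-1}\Psi'(z_j)$. By (6) and (8),

$$\bar\sigma_{j+1}-\bar\sigma_j=\frac1{T-t}\int_{z_j}^{z_{j+1}}G(\Psi(z))\,dz=m_jG(\Psi(z_j))+O(h\omega_j).\tag{11}$$

For a symmetric field $U$, let $s_j(t)A$ be the mean of $\nabla U(t)$ on $\{|x|<\ell_j\}$, and put

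$$\sigma_j=\bar\sigma_0+s_j.$$

The bounded term $\bar\sigma_0$ stands for the absent scales $j<0$. Its time integral is $O(h)$.

We seek $u=U+v$, where $U$ is the Stokes velocity and $v$ accounts for inertia and the variable coefficients. With time norms over $(0,T)$, let

$$\|v\|_{\mathcal V}=\|(\eta\partial_tv,\nabla v,\nabla^2v)\|_{L^3L^q}+\eta^{1/3}\|v\|_{L^\infty L^\infty}.$$

Let $\mathcal K$ be the set of pairs $(U,v)$ of continuous symmetric fields on $[0,T]\times\mathbb R^n$ such that, for all $t<T$:

- **(K1)** $\ell_j^{1/2}\|\nabla^2U(t)\|_{L^q(|x|>\ell_j)}\le h^{-1/4}\omega_j(t)$ for all $j\in\mathbb Z$;
- **(K2)** $|\sigma_j-\bar\sigma_j|\le h^{1/2}\tau_j^{-1}w(z_j)$ for all $j\ge0$;
- **(K3)** $\|U\|_{L^\infty W^{1,q}}+\|\partial_tU\|_{L^3L^q}\le1$;
- **(K4)** $\|v\|_{\mathcal V}\le h$.

Give $\mathcal K$ the topology of locally uniform convergence. It is convex. It is closed, by weak lower semicontinuity and because $s_j$ is a boundary integral of $U$. Locally in space, both fields are bounded in $L^\infty W^{1,q}\cap W^{1,3}L^q$; for $v$ this follows from the trace theorem. So $\mathcal K$ is compact by the Arzelà–Ascoli theorem.

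To see that $\mathcal K$ is nonempty, take a radial cutoff $\zeta$ supported in the unit ball and equal to $1$ for $|x|\le1/2$. The field

$$V_\alpha=\frac1n\sum_\beta\partial_\beta\big[\zeta\,(x_\beta(Ax)_\alpha-x_\alpha(Ax)_\beta)\big]$$

is symmetric and equals $Ax$ for $|x|\le1/2$. Set $v=0$ and $U=\sum_{j\ge0}(\bar\sigma_{j+1}-\bar\sigma_j)\ell_jV(x/\ell_j)$. Then $\sigma_j=\bar\sigma_j$. By (11), the coefficients $\bar\sigma_{j+1}-\bar\sigma_j$ are $O(\omega_j)$, with time derivatives $O(h\tau_j^{-2})$. This gives (K1) and (K3) for small $h$.

Now fix $(U,v)\in\mathcal K$ and put $u=U+v$. For $j\ge0$ define

$$\Phi_j(t)=\Psi(0)-\int_t^T\sigma_j,\qquad L_j=e^{\Phi_j}.$$

For small $h$, (K2) and (6) give $\sigma_j>0$ and

$$|\Phi_j-\Psi(z_j)|\le h^{1/2}W(z_j)\le(S_1-S)\log(1+z_j).\tag{12}$$

Consequently, for a fixed $S_2\ge1$,

$$c(1+z_j)^{-S_2}\le L_j\le C(1+z_j)^{-S}.\tag{13}$$

By (7),

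$$m_j\big(L_j^{2d}+L_j^{2d-1}+L_j^{(5d-4)/4}\big)\le C\omega_j.\tag{14}$$

Put $\theta=1/(2dS_2)$, and take $h$ so small that $1+h\le2^{\theta/2}$.

**Lemma 6.** *We have $\nabla u\in L^1(0,T';L^\infty)$ for $T'<T$. For each $j\ge0$,*

$$\|\nabla U(t)\|_{L^\infty(|x|\ge\ell_j/2)}\le\frac{Ch^{-1/4}}{\tau_j+T-t}.\tag{15}$$

*Moreover there is $E_j(t)\ge0$ with $\int_0^TE_j\le Ch^{3/4}$ and*

$$\ell_j^{1/2}\|\nabla^2u\|_{L^q(|x|>\ell_j/2)}\le CE_j,$$

*such that, for any fixed $M$, on the region $\ell_j/2\le|x|\le M\ell_jL_j^{-d}$,*

$$|\nabla u-\sigma_jA|\le C_ME_j,\qquad|u_\alpha-\sigma_jA_{\alpha\alpha}x_\alpha|\le C_ME_j|x_\alpha|.$$

*Proof.* By Morrey's inequality and (K1), the oscillation of $\nabla U$ on $\{\ell_{i+1}\le|x|\le\ell_i\}$ is at most $Ch^{-1/4}\omega_i$. Sum these bounds from infinity, using $\nabla U\in L^q$ and (10). This gives (15), and hence the first assertion.

Now sum from the $j$-th shell instead, and compare with the mean over $\{|x|<\ell_j\}$. By (10),

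$$|\nabla U(x)-s_jA|\le Ch^{-1/4}\omega_j\Big(\frac{|x|}{\ell_j}+\frac{\ell_j}{|x|}\Big)^\theta\qquad(x\ne0).\tag{16}$$

In the stated region, (13) gives $(|x|/\ell_j)^\theta\le C_M(1+z_j)^{1/2}$. So the bounds on $\nabla u$ and $\nabla^2u$ hold with

$$E_j=h^{-1/4}\omega_j(1+z_j)^{1/2}+\bar\sigma_0+\|\nabla v\|_{W^{1,q}},$$

whose integral is $O(h^{3/4})$.

For the last bound, integrate $\partial_\alpha u_\alpha$ along the perpendicular segment $x(s)$, $0\le s\le1$, from $\{x_\alpha=0\}$ to $x$. On it, $s|x|\le|x(s)|\le|x|$. Now use (16) and $\int_0^1s^{-\theta}ds\le2$. ∎

In particular, $u$ has an equivariant, volume-preserving, bi-Lipschitz flow on $[0,T)$.

## 5. The wave packets

For $j\ge0$, let $\lambda_j=(h\ell_jL_j(0))^{-1}$. Let $\phi_j$ be transported by $u$, with initial value

$$\phi_j(0,x)=\frac{\sqrt{m_j}\,L_j(0)^d}{\lambda_j}\,\chi(y)\cos(\lambda_jx_n),\qquad x=\ell_je^{\Phi_j(0)A}y.\tag{17}$$

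These data depend on $U$ through $\Phi_j(0)$. They are chosen so that every packet has bounded aspect ratio as $t\to T$.

On the initial support, $\ell_j^n<|x'|^{n-1}|x_n|<(2\ell_j)^n$. Hence the supports are pairwise disjoint at all times. Put $g_j=\nabla\phi_j$ and $\Sigma_j=g_j\otimes g_j$.

**Lemma 7.** *For small $h$, all $j\ge0$ and all $t<T$, the following hold.*

*(a) The support of $g_j$ has measure at most $C\ell_j^n$ and lies in $\{\ell_j/2\le|x|\le R_j\}$, where $R_j=C\ell_jL_j^{-d}\le C'\ell_j^{1/2}$.*

*(b) $\|g_j\|_\infty\asymp\sqrt{m_j}\,L_j^d$.*

*(c) $\mathbb P\operatorname{div}\Sigma_j=\mathbb Pf_j$, where $f_j$ is supported in $\operatorname{supp}g_j$ and $\|f_j\|_q\le Cm_jL_j^{2d-1}\ell_j^{-1/2}$.*

*(d) $\int K:\Sigma_j\,dx=m_jG(\Phi_j)+O(h^{3/4}\omega_j)$.*

*Proof.* **(a)** For $y\in\operatorname{supp}\chi$, let $\bar X(t)=\ell_je^{\Phi_j(t)A}y$, and let $X(t)$ be the trajectory starting at $\bar X(0)$. We have $\ell_j\le|\bar X|\le C\ell_jL_j^{-d}$.

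As long as each coordinate of $X$ is within a factor $2$ of that of $\bar X$, Lemma 6 gives $\dot X_\alpha=(\sigma_jA_{\alpha\alpha}+O(E_j))X_\alpha$. By continuity,

$$X_\alpha=(1+O(h^{3/4}))\bar X_\alpha\qquad\text{for all }t<T.\tag{18}$$

Together with volume preservation, (13) and the choice of $h$, this proves (a).

**(b)** In (17), each $x$-derivative falling on $\chi(y)$ costs at most $C/(\ell_jL_j(0))=Ch\lambda_j$. Also $\lambda_jx_n=Ny_n$, where $N=h^{-1}L_j(0)^{-n}\ge c/h$. So the normalized gradient $\hat g=g_j(t,X)/(\sqrt{m_j}L_j^d)$ satisfies

$$\hat g=-\chi(y)\sin(Ny_n)e_n+O(h^{3/4})\tag{19}$$

at $t=0$. By Lemma 6,

$$\frac{d\hat g}{dt}=-\sigma_j(A+dI)\hat g+O(E_j)\hat g.$$

The matrix $\sigma_j(A+dI)$ is nonnegative and annihilates $e_n$. Gronwall's inequality therefore gives (19) for all $t<T$. This proves (b).

**(d)** Change variables from $X$ to $y$; the Jacobian is $\ell_j^n$. By (18) and (19),

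$$\int K:\Sigma_j\,dx=m_jL_j^{2d}\Big(\int K_{nn}(e^{\Phi_jA}y)\chi^2\sin^2(Ny_n)\,dy+O(h^{3/4})\Big).$$

The $y_n$-derivative of $K_{nn}(e^{\Phi A}y)\chi^2$ is bounded uniformly in $\Phi$, because $|x_n\partial_nK(x)|\le C|x|^{-n}$ and $|y_n|\ge1$. One integration by parts replaces $\sin^2$ by $1/2$, with error $O(1/N)$. Now use (14).

**(c)** Write $g=g_j$ and define

$$\Omega_{\alpha\beta\gamma}=g_\alpha\partial_\beta g_\gamma-g_\beta\partial_\alpha g_\gamma,\qquad(f_j)_\alpha=\sum_\beta\Omega_{\alpha\beta\beta}.$$

Since $g$ is a gradient, $\operatorname{div}\Sigma_j=f_j+\nabla|g|^2$.

The packet stays away from $0$, in a region where $u\in L^1_tW^{2,q}$. So $\phi_j\in L^\infty_tW^{2,q}$, and the transport equation can be differentiated twice along almost every trajectory. With summation over $l$, this gives

$$
\begin{aligned}
(\partial_t+u\cdot\nabla)\Omega_{\alpha\beta\gamma}={}&-\partial_\alpha u_l\,\Omega_{l\beta\gamma}-\partial_\beta u_l\,\Omega_{\alpha l\gamma}-\partial_\gamma u_l\,\Omega_{\alpha\beta l}\\
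&-(g_\alpha\partial_\beta\partial_\gamma u_l-g_\beta\partial_\alpha\partial_\gamma u_l)\,g_l.
\end{aligned}
$$

Only components with $\alpha\ne\beta$ are nonzero. For these, $-(A_{\alpha\alpha}+A_{\beta\beta}+A_{\gamma\gamma})\le2d-1$. Lemma 6 and (b) give

$$\frac d{dt}\|\Omega\|_q\le\big((2d-1)\sigma_j+CE_j\big)\|\Omega\|_q+Cm_jL_j^{2d}\ell_j^{-1/2}E_j.\tag{20}$$

Since $L_j\le C$, the quantity $Y=\ell_j^{1/2}\|\Omega\|_q/(m_jL_j^{2d-1})$ satisfies $Y'\le CE_j(Y+1)$.

At $t=0$, in a product $g_\alpha\partial_\beta g_\gamma$ with $\alpha\neq\beta$, one of $\alpha,\beta$ differs from $n$. The corresponding derivative falls on $\chi$. Hence

$$|\Omega(0)|\le Ch\lambda_jm_jL_j(0)^{2d}=Cm_jL_j(0)^{2d-1}/\ell_j.$$

So $Y(0)\le C$, and $Y$ stays bounded. ∎

Set $\phi=\sum_j\phi_j$, $\Sigma=\sum_j\Sigma_j=\nabla\phi\otimes\nabla\phi$, and $f=\sum_jf_j$. They are supported in a fixed ball. By (17), Lemma 7 and (14),

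$$\|\phi_j\|_\infty\le C\sqrt{m_j}\,\ell_j,\qquad\|\Sigma_j\|_\infty\le C\omega_j,\qquad\|\Sigma\|_q\le C\sum_{j\ge0}m_j\ell_j^{1/2}\le Ch.\tag{21}$$

The series for $\phi$ converges in $W^{1,2q}$, uniformly in $t$ and in $(U,v)$.

For $r\le q$, Hölder's inequality gives

$$\|f_j\|_r\le C\omega_j\ell_j^{n/r-1}\le C(T-t)^{-2}\tau_j\ell_j^{n/r-1}.$$

Choose $r_0\in(n,q)$ with $2^{1-n/r_0}<1+h$. Then

$$\|f(t)\|_r\le C_h(T-t)^{-2}\qquad(1\le r\le r_0).\tag{22}$$

## 6. The fixed point

### 6.1 The Stokes part

Define $U_i=\mathcal T\Sigma_i$ and $\tilde U=\mathcal T\Sigma=\sum_{i\ge0}U_i$. We show that $\tilde U$ satisfies (K1)–(K3) when $h$ is small.

**(K1).** By Lemma 7(c) and the Calderón–Zygmund inequality,

$$\ell_j^{1/2}\|\nabla^2U_i\|_q\le Cm_iL_i^{2d-1}(\ell_j/\ell_i)^{1/2}.\tag{23}$$

We claim that, for $i\ge0$ and $j\in\mathbb Z$,

$$\ell_j^{1/2}\|\nabla^2U_i\|_{L^q(|x|>\ell_j)}\le C2^{-|i-j|/4}\omega_i.$$

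There are three cases.

- If $\ell_j\le\ell_i$, use (23) and (14).
- If $\ell_i<\ell_j\le2R_i$, then $(\ell_j/\ell_i)^{1/2}\le CL_i^{-3d/4}(\ell_i/\ell_j)^{1/4}$. Since $2d-1-3d/4=(5d-4)/4$, (23) and (14) apply again.
- If $\ell_j>2R_i$, use the kernel bound $|\nabla^2U_i(x)|\le C\omega_i\ell_i^n|x|^{-n-1}$.

Summing over $i$ with (10) bounds the left side of (K1) by $C\omega_j\le h^{-1/4}\omega_j$.

**(K2).** Consider the mean of $\nabla U_i$ over $\{|x|<\ell_j\}$. For $i\ge j$, (3) bounds it by

$$C\ell_j^{-1/2}\|\Sigma_i\|_q\le C2^{-(i-j)/2}\omega_i.$$

For $i<j$, it differs from $\nabla U_i(0)$ by at most $C2^{-(j-i)/2}\omega_i$, by Morrey's inequality and (23). Thus, by (4) and Lemma 7(d), the strain associated with $\tilde U$ is

$$\tilde\sigma_j=\bar\sigma_0+\sum_{0\le i<j}m_iG(\Phi_i)+O\Big(\omega_j+h^{3/4}\sum_{i<j}\omega_i\Big).$$

Subtract the sum of (11). Using (10) and $\omega_j\le h\tau_j^{-1}w(z_j)$, we get

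$$|\tilde\sigma_j-\bar\sigma_j|\le\sum_{0\le i<j}m_i|G(\Phi_i)-G(\Psi(z_i))|+Ch^{3/4}\tau_j^{-1}w(z_j).$$

By (8), (12) and (9), the sum is at most

$$C_1h^{1/2}\sum_{0\le i<j}\frac{m_iW(z_i)}{(1+z_i)^2}\le\frac{2C_1h^{1/2}}{T-t}\int_0^{z_j}\frac{W(s)}{(1+s)^2}ds\le\tfrac12h^{1/2}\tau_j^{-1}w(z_j).$$

This gives (K2) for small $h$.

**(K3).** By (3) and (21), $\|\tilde U\|_{W^{1,q}}\le Ch$. The stress satisfies

$$\partial_t\Sigma+\partial_l(u_l\Sigma)=-\nabla u^T\Sigma-\Sigma\nabla u.$$

Since $u(t,0)=0$, Morrey's inequality gives $|u|\le C\|\nabla u\|_q$ on $\operatorname{supp}\Sigma$. By (3),

$$\|\partial_t\tilde U\|_q\le C\big\||u||\Sigma|\big\|_q+C\big\||\nabla u||\Sigma|\big\|_{q/3}\le Ch\|\nabla u\|_q.$$

This gives (K3). It also shows that $\tilde U$ extends continuously to $t=T$.

**We now fix $h$.** From here on, constants may depend on $h$, but not on $\eta$ or $\eta_0$.

### 6.2 Inertia and variable coefficients

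**Lemma 8.** *Let $v_0$ be divergence free, and let $H_2$ be supported in a fixed ball. The solution of*

$$\eta\partial_t\tilde v-\Delta\tilde v=\mathbb P(\eta H_1+H_2),\qquad\tilde v(0)=v_0\tag{24}$$

*satisfies*

$$\|\tilde v\|_{\mathcal V}\le C\eta^{1/4}\big(\|v_0\|_{W^{1,q}}+\|\nabla^2v_0\|_n\big)+C\eta^{1/2}\|H_1\|_{L^3L^q}+C\|H_2\|_{L^3L^q}.$$

*Proof.* We treat the three contributions separately. Heat kernel bounds give

$$\|(\nabla,\nabla^2)e^{t\Delta/\eta}v_0\|_q\le C(\eta/t)^{1/4}\big(\|v_0\|_{W^{1,q}}+\|\nabla^2v_0\|_n\big),$$

and $t^{-1/4}\in L^3(0,T)$. Also $\|e^{t\Delta/\eta}v_0\|_\infty\le C\|v_0\|_{W^{1,q}}$. This handles $v_0$.

For zero initial data, maximal regularity for the heat equation bounds $(\eta\partial_t\tilde v,\nabla^2\tilde v)$ in $L^3L^r$, $1<r<\infty$, by the right side of (24). The constant is independent of $\eta$, by rescaling time.

The contribution of $H_1$ is $\int_0^te^{(t-s)\Delta/\eta}\mathbb PH_1\,ds$. Its gradient in $L^q$ and its supremum are bounded by the convolutions of $\|H_1\|_q$ with $C(\eta/t)^{1/2}$ and $C(\eta/t)^{1/4}$, respectively. Young's inequality gives the claim for $H_1$.

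For $H_2$, maximal regularity with $r=q/3$ and Sobolev's inequality bound $\nabla\tilde v$ in $L^3L^q$. The supremum is bounded by the convolution of $\|H_2\|_q$ with

$$C\eta^{-1}\min\{(\eta/t)^{1/4},(\eta/t)^{3/4}\}.$$

This kernel has $L^{3/2}(0,\infty)$ norm $C\eta^{-1/3}$. ∎

Define $\tilde v$ by (24), with $v_0=-\tilde U(0)$ and

$$H_1=-(1+F_1(\phi))(\partial_tU+u\cdot\nabla u),\qquad H_2=-\eta F_1(\phi)\partial_tv+\operatorname{div}(F_2(\phi)D(u)).$$

The norms of $v_0$ in Lemma 8 are bounded, by (K3) and (22). By (K3) and (K4), $\|H_1\|_{L^3L^q}\le C\eta^{-1/3}$.

The terms of $H_2$ containing $v$ are $O(\eta_0)$ in $L^3L^q$, because $\|\phi\|_{W^{1,q}}\le C$. For the remaining term, (21), (K1) and (15) give

$$\|\operatorname{div}(F_2(\phi)D(U))\|_q\le\sum_{j\ge0}\|\operatorname{div}(F_2(\phi_j)D(U))\|_q\le C\eta_0\sum_{j\ge0}\tau_j^{-3/2}\ell_j^{1/2}\le C\eta_0.$$

Therefore $\|\tilde v\|_{\mathcal V}\le C(\eta^{1/6}+\eta_0)\le h$ if $\eta_0$ is small. All these operations respect the symmetry. So $(U,v)\mapsto(\tilde U,\tilde v)$ maps $\mathcal K$ into itself.

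### 6.3 Continuity

Suppose that $(U^i,v^i)\to(U,v)$ in $\mathcal K$. For each $j$ we have $\Phi_j^i(0)\to\Phi_j(0)$, so the data (17) converge smoothly.

For $t<T$, the flows converge locally uniformly, by the uniform Lipschitz bounds of Lemma 6. Away from $0$ they are locally bounded in $W^{2,q}$, so they converge locally in $C^1$ there. Hence each packet converges in $C^1$. The tails of the series are uniformly small, so $\phi^i(t)\to\phi(t)$ in $W^{1,2q}$ and $\tilde U^i(t)\to\tilde U(t)$ in $W^{1,q}$.

The fields $\partial_tU^i$, $\partial_tv^i$ and $\nabla u^i$ converge weakly in $L^3L^q$. Their coefficients in $H_1^i$ and $H_2^i$ converge boundedly and pointwise. Thus $H_1^i$ and $H_2^i$ converge in distributions and, being bounded, weakly in $L^3L^q$. It follows that $\tilde v^i\to\tilde v$ in distributions. Since $\mathcal K$ is compact, the images converge in $\mathcal K$.

### 6.4 Proof of Proposition 3

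The Schauder–Tychonoff theorem gives a fixed point $(U,v)$. Adding $-\Delta U=-\mathbb P\operatorname{div}\Sigma$ to (24) shows that $u=U+v$ and $\phi$ solve (2), with $u(0)=0$. The velocity is bounded by (K3) and (K4).

**(a)** By Lemma 7(a), the sum defining $\phi(0)$ is locally finite outside $0$. From (17),

$$\|\phi_j(0)\|_{W^{l,p}}\le C_l\sqrt{m_j}\,L_j(0)^d\lambda_j^{l-1}\ell_j^{n/p}\qquad(l\ge0).$$

Interpolation and the bound $L_j(0)\le C\tau_j^S$ give

$$\|\phi_j(0)\|_{B^{1+n/p+\delta}_{p,1}}\le C\tau_j^{-1/2}L_j(0)^{d-n/p}\lambda_j^\delta\le C\tau_j^{S(d-n/p)-1/2}\lambda_j^\delta.\tag{25}$$

The exponent of $\tau_j$ is positive by (7), and $\lambda_j\le C2^j\tau_j^{-S_2}$. So the series converges for small $\delta>0$.

**(b)** Only the rate remains to be proved. The supports are disjoint, so $\|\nabla\phi\|_\infty^2\asymp\sup_jm_jL_j^{2d}$. By (14), this is at most $C\sup_j\omega_j\le C/(T-t)$. For the lower bound, choose $j\ge0$ with $1\le z_j\le2$ and use (13).

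**(c)** Write the momentum equation as

$$\eta\partial_tu-\Delta u+\nabla(P+|\nabla\phi|^2)=H-\eta\,u\cdot\nabla u,$$

where

$$H=-f-\eta F_1(\phi)(\partial_tu+u\cdot\nabla u)+\operatorname{div}(F_2(\phi)D(u)).$$

The field $H$ is compactly supported. By (22) and Section 6.2, it lies in $L^3(0,T';L^r)$ for $1<r\le r_0$.

Since $u(0)=0$ and $\partial_tu\in L^3L^q$, we have $u\in L^\infty(L^q\cap L^\infty)$. So $u\cdot\nabla u\in L^3L^r$ for $n\le r\le q$, and maximal regularity proves (c) for $n\le r\le r_0$.

If (c) holds for some $r$, then $u\in L^\infty(0,T';L^r)$. Hence $u\cdot\nabla u\in L^3(0,T';L^{r_1})$ whenever $1/r\le1/r_1\le1/r+1/q$. Finitely many repetitions give (c) for every $r>1$. ∎

This completes the proof of Theorem 1.

## 7. Proof of Theorem 2

Put $\eta=\varepsilon^2/\nu^2$, and seek the solution in the form $(\nu\eta u,\varepsilon b)(\nu\eta t,x)$. The induction equation is unchanged, and the momentum equation becomes

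$$\eta(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla P=\operatorname{div}(b\otimes b).$$

### 7.1 Dimension two

Apply Proposition 3 with $F_1=F_2=0$, and set $b=\nabla^\perp\phi$. Then $b$ solves the induction equation, and

$$b\otimes b=|\nabla\phi|^2I-\nabla\phi\otimes\nabla\phi.$$

So $(u,b)$ solves the rescaled system. The argument of Section 2 puts it in the class (1) on every $[0,T']$ with $T'<T$. The uniqueness theorem of [14] and the blow-up of $\|b\|_\infty$ identify the lifespan.

### 7.2 Dimension three

We repeat the construction with $q=6$, $F_1=F_2=0$, and

$$d=1,\qquad A=\operatorname{diag}(-\tfrac12,-\tfrac12,1),\qquad\Sigma_j=-b_j\otimes b_j.$$

Magnetic packets $b_j$ replace the gradients $g_j$, and $K$ is defined by (4) with the new $A$. Two ingredients must be checked again: the profile $\Psi$ and Lemma 7.

**The profile.** Now

$$G(\Phi)=-\tfrac12e^{2\Phi}\int K_{33}(e^{\Phi A}y)\chi^2dy,$$

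and (5) holds as before. Use the symbol from Lemma 4 and the fundamental solution $-|x|/8\pi$ of $\Delta^2$. They give

$$-K_{33}(x)=\frac{\partial_3^2(\partial_1^2+\partial_2^2)|x|}{8\pi}=\frac{s^2-10s+4}{8\pi|x_3|^3(1+s)^{7/2}},\qquad s=\frac{|x'|^2}{x_3^2}.$$

Hence $e^\Phi G(\Phi)$ has a positive limit at $+\infty$. Changing variables from $\Phi$ to $s$ gives

$$\int_\Phi^\infty G=\int c(y)\chi(y)^2\,J\big(e^{-3\Phi}|y'|^2/y_3^2\big)\,dy,\qquad J(s)=\int_0^s\frac{r^2-10r+4}{r^{2/3}(1+r)^{7/2}}\,dr,$$

where $c(y)$ is positive and continuous.

Dropping $r^2$ from the numerator gives a lower bound for $J$ that starts at $0$, increases, and then decreases. In terms of the Beta function, its limit at infinity is

$$4\,\mathrm B(\tfrac13,\tfrac{19}6)-10\,\mathrm B(\tfrac43,\tfrac{13}6)=\big(4-\tfrac{20}{13}\big)\mathrm B(\tfrac13,\tfrac{19}6)>0.$$

So $\int_\Phi^\infty G$ has a positive lower bound on every half-line $\Phi\le\Phi_0$. Condition (i) of Lemma 5 therefore holds for large $R$. Since $p>3$, we can choose $S<S_1$ satisfying (7).

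**The packets.** With $y$ and $\lambda_j$ as in (17), let $b_j$ solve the induction equation with

$$b_j(0)=\frac{\sqrt{m_j}L_j(0)}{\lambda_j}\operatorname{curl}\Big(\chi(y)\sin(\lambda_j|x'|)\,\frac{(-x_2,x_1,0)}{|x'|}\Big).$$

The supports are disjoint as before, and each $\Sigma_j$ is equivariant. The proof of (18) and of Lemma 7(a) is unchanged, since $L_j^{-1/2}\le CL_j^{-1}$.

Each derivative that does not fall on the oscillating factor costs at most $Ch\lambda_j$. So $\hat b=b_j(t,X)/(\sqrt{m_j}L_j)$ initially satisfies

$$\hat b=\chi(y)\cos(N|y'|)e_3+O(h^{3/4}),\qquad N=h^{-1}L_j(0)^{-3/2}\ge c/h.$$

This persists for all $t<T$, because

$$\frac{d\hat b}{dt}=-\sigma_j(I-A)\hat b+O(E_j)\hat b,$$

and $I-A$ is nonnegative and annihilates $e_3$. Parts (b) and (d) follow as before, now integrating by parts in $|y'|$.

For (c), take $f_j=-b_j\cdot\nabla b_j$. Since $b_j\cdot\nabla$ commutes with $\partial_t+u\cdot\nabla$,

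$$(\partial_t+u\cdot\nabla)f_j=(\nabla u)f_j-(b_j\otimes b_j):\nabla^2u.$$

The largest eigenvalue of $A$ is $1$, so $\|f_j\|_q$ satisfies (20) with $d=1$. At $t=0$, the horizontal components of $b_j$ carry a factor $h$, and $\partial_3$ falls only on $\chi$. Hence

$$|f_j(0)|\le Ch\lambda_jm_jL_j(0)^2=Cm_jL_j(0)/\ell_j.$$

This proves (c).

**Conclusion.** The stress now satisfies $\partial_t\Sigma+\partial_l(u_l\Sigma)=\nabla u\,\Sigma+\Sigma\nabla u^T$, which gives the same bound in (K3). The rest of Section 6 uses the packets only through Lemma 7 and their continuous dependence on the flow. It therefore gives a solution with $b=\sum_jb_j$ and $\|b(t)\|_\infty\asymp(T-t)^{-1/2}$, whose velocity has the regularity in Proposition 3(c).

The right side of (25) bounds $\|b_j(0)\|_{B^{3/p+\delta}_{p,1}}$, which gives the estimate on $b_0$. The transport argument of Section 2, applied to the induction equation, puts the solution in the class (1) on every $[0,T']$ with $T'<T$. Uniqueness [14] finishes the proof. ∎
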